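\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newcommand{\kk}{{\mathsf{k}}}
\newcommand{\bkk}{{\bar{\mathsf{k}}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\rG}{\mathrm{G}}
\newcommand{\rc}{\mathrm{c}}
\newcommand{\tD}{{\tilde{D}}}
\newcommand{\type}[1]{$\mathsf{X}_{(#1)}$}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Res}{Res}
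\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\CH}{CH}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\title[Stable rationality of Fano threefolds]{Stable rationality over non-closed fields\\ of Fano threefolds of multidegree $(1,1,1,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the stable rationality problem, over any field of characteristic~$0$, for Fano threefolds of Picard number~$1$ that are forms of a divisor of multidegree $(1,1,1,1)$ in $(\PP^1)^4$. Such a threefold is stably rational if and only if it has a point and a decomposition of the diagonal, and this happens if and only if it receives a $J[2]$-equivariant morphism from its intermediate Jacobian~$J$. Both possibilities occur for every transitive Galois action on the factors, and there are stably rational examples over~$\QQ$. The construction applies to twisted moduli spaces of parabolic bundles on curves of any genus.
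\end{abstract}
\maketitle

\section{Introduction}

\subsection{The results}\label{ss:results}

Let $\kk$ be a field of characteristic~$0$. In~\cite{KP} Kuznetsov and Prokhorov studied the six families of geometrically rational Fano threefolds with $\rho(X)=1$ and $\rho(X_\bkk)>1$, and found rationality criteria for five of them. This paper is about the sixth family, \type{1,1,1,1}, for which $X_\bkk$ is a smooth divisor of multidegree $(1,1,1,1)$ in~$(\PP^1)^4$. The Galois group permutes the factors through a subgroup $\rG_X\subset\fS_4$, and $\rho(X)=1$ exactly when $\rG_X$ is transitive.

It was conjectured in~\cite[Conjecture~1.3]{KP} that such a threefold is never rational. Katzarkov, Kontsevich, Pantev and Yu have since derived this from their theory of atoms~\cite[\S1]{KKPY}. Stable rationality is a different matter. The lattice $\Pic(X_\bkk)$ is a permutation module, so it gives no obstruction. On the other hand, a toric degeneration provides unirational members that are not stably rational when $\rG_X$ contains the Klein group~\cite[Theorem~1.4]{KP}. We determine exactly which members are stably rational.

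To state the answer, recall from~\cite[Lemmas~2.4 and~2.5]{KP} that $X_\bkk$ has four extremal contractions. Each is the blowup of $(\PP^1)^3$ along a genus~$1$ curve $\Gamma$ of multidegree~$(2,2,2)$. Thus the intermediate Jacobian $J$ of~$X$ (see~\cite{BW}) is an elliptic curve over~$\kk$ with $J_\bkk\cong\Pic^0(\Gamma)$. A translation of $\Gamma$ of order~$2$ preserves every pencil of degree~$2$, so it extends to $(\PP^1)^3$ and lifts to~$X_\bkk$. The resulting action of $J[2]$ on~$X$ does not depend on the contraction and is defined over~$\kk$, see~\S\ref{ss:jacobian}. We let $J[2]$ act on $J$ by translations.

\begin{theorem}\label{thm:main}
Let $X$ be a Fano threefold of type~\type{1,1,1,1} over~$\kk$ with $\rho(X)=1$. The following conditions are equivalent:
\begin{enumerate}
\item $X$ is stably rational over~$\kk$;
\item $X$ is retract rational over~$\kk$;
\item $X(\kk)\ne\varnothing$ and $X$ is universally $\CH_0$-trivial;
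\item there is a $J[2]$-equivariant morphism $J\to X$ defined over~$\kk$.
\end{enumerate}
\end{theorem}

So, for these threefolds the obstruction of Voisin and Colliot-Th\'el\`ene--Pirutka~\cite{Voi,CTP} is the only one apart from the absence of points, and it is decided by a curve of genus~$1$. The next theorem shows that both possibilities occur for every transitive group.

\begin{theorem}\label{thm:examples}
\begin{enumerate}
\item Over a pseudo-algebraically closed field of characteristic~$0$, every threefold of type~\type{1,1,1,1} is stably rational. Consequently, every such threefold over~$\kk$ becomes stably rational over a finitely generated regular extension of~$\kk$.
\item There is a stably rational threefold of type~\type{1,1,1,1} over~$\QQ$ with $\rG_X=\fS_4$.
\item For any quartic field extension $K/\kk$, the generic divisor of multidegree $(1,1,1,1)$ through a fixed $\kk$-point of $\Res_{K/\kk}\PP^1$ is not stably rational over its field of definition $\kk(t_1,\dots,t_{14})$.
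\end{enumerate}
\end{theorem}

A regular extension does not change~$\rG_X$. Hence no obstruction to stable rationality depends only on $X_\bkk$ and~$\rG_X$, and by~\cite{KKPY} every member with $\rho(X)=1$ yields a stably rational non-rational threefold. Part~(iii) includes the cyclic case, which is not covered by~\cite[Theorem~1.4]{KP}.

The implication (iv)$\Rightarrow$(i) in Theorem~\ref{thm:main} is a special case of a result that holds in all dimensions. The terminology is explained in~\S\ref{sec:orders}.

\begin{theorem}\label{thm:moduli}
Let $\cA$ be a parabolic order with discriminant of odd degree on a smooth projective geometrically connected curve~$C$. Let $\sN\neq\varnothing$ be the moduli space of stable $\cA$-modules with trivial norm. Assume that there is a $\Jac(C)[2]$-equivariant rational map $\Jac(C)\dashrightarrow\sN$ over~$\kk$, or that $\kk$ is pseudo-algebraically closed. Then $\sN$ is stably rational if and only if $\Pic(\sN_\bkk)$ is a stably permutation Galois module.
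\end{theorem}

If $C=\PP^1$ the assumption always holds, and if the discriminant has degree~$5$ then $\sN$ is a quartic del Pezzo surface. For these surfaces the conclusion is due to Tschinkel and Zhang~\cite{TZ}, who extended the examples of~\cite{BCSS}. This is the closest earlier result; its proof uses a variety with one apparent double point and is different from ours. We do not treat type~\type{3,3}, the only other family of~\cite{KP} for which stable rationality is in question.

\subsection{The proofs}

In~\S\ref{sec:orders} we introduce modules over an order $\cA$ in a quaternion algebra over~$\kk(C)$. A module with a suitable framing has an invariant in the unramified cohomology of~$C$. It is defined by a reduced norm, as in Bloch's work on zero-cycles on conic bundles~\cite{Bl}. An equivariant map from the Jacobian plays the role of a universal cycle in the sense of~\cite{Voi} and forces this invariant to vanish.

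The main construction is in~\S\ref{sec:construction}. We consider the variety of triples $(P,b,b')$, where $b$ is a section of a twist of the module~$P$, $b'$ is a section of the same twist of~$\cA$, and the two sections have equal reduced norms. The projection to $b'$ shows that this variety is rational, because $P$ is a Hecke modification of~$\cA$ (compare the use of such modifications in~\cite{KS}). The fiber over $P$ consists of isotropic sections of a quadratic bundle of rank~$8$, and it is rational when the invariant of $P$ vanishes.

In~\S\ref{sec:threefolds} we identify a threefold of type~\type{1,1,1,1} that has a point with a moduli space of modules on a curve of genus~$1$. Over~$\mathbb{C}$ this moduli space was described by Boozer~\cite{Bo}. In~\S\ref{sec:converse} we construct an equivariant morphism from a decomposition of the diagonal; only here is the assumption $\rho(X)=1$ needed. The examples are in~\S\ref{sec:examples}. Non-rationality of $X$ is not used anywhere.

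\section{Modules over quaternion orders}\label{sec:orders}

In this section and the next, $C$ is a smooth projective geometrically connected curve of genus~$g$ over~$\kk$, and $D\subset C$ is a reduced divisor of \emph{odd} degree. The letter $F$ denotes a field extension of~$\kk$.

\subsection{Moduli spaces}\label{ss:moduli}

A \textsf{parabolic order} with discriminant $D$ is a coherent $\cO_C$-algebra $\cA$ such that $\cA_\bkk$ is the algebra of endomorphisms of a rank~$2$ bundle $E_0$ preserving a given line in each fiber over~$D$. Its generic fiber is a quaternion algebra~$A$, with class $\alpha\in H^2(\kk(C),\ZZ/2)$. For instance, a maximal order in a quaternion algebra ramified exactly along $D$ is parabolic.

The quotient of $\cA|_D$ by its radical is the structure sheaf of an \'etale double covering $\tD\to D$, which represents the residue of~$\alpha$. We put $\mathfrak{r}=\ker(\cA\to\cO_\tD)$. This ideal is locally principal, and the reduced norm of a local generator vanishes to order~$1$ along~$D$.

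By a \textsf{module} over $F$ we mean a locally free right $\cA_F$-module $P$ of rank~$1$. The reduced norms of its transition functions define a line bundle $\Nrd(P)$, the \textsf{norm} of~$P$, together with a quadratic map $\Nrd\colon P\to\Nrd(P)$. Geometrically, modules correspond to rank~$2$ bundles $E$ with a line in each fiber over~$D$: the module $P$ is the sheaf of maps $E_0\to E$ that respect the lines, and $\Nrd(P)=\det E\otimes\det E_0^{-1}$.

We call $P$ \textsf{stable} if this parabolic bundle is stable for the weights~$(0,\frac12)$. This does not depend on~$E_0$. Indeed, a line subbundle of $E$ of degree $d$ that contains $m$ of the lines corresponds to an $\cA$-invariant subbundle of $P$ of rank~$2$ and degree $2d+m-\deg E_0-\deg D$, while $\deg P=2\deg E-2\deg E_0-\deg D$. So the condition is geometric slope stability with respect to $\cA$-invariant subsheaves.

For $L\in\Pic(C_F)$ let $\sN(L)$ be the moduli space over $F$ of stable modules with norm~$L$, and put $\sN=\sN_\cA=\sN(\cO_C)$. We assume that $\sN\ne\varnothing$. Since $\deg D$ is odd, semistability implies stability, so $\sN(L)$ is smooth, projective and geometrically integral~\cite{MeS}. Tensoring with line bundles and with~$\mathfrak{r}$ shows that it is a form of~$\sN$. Tensoring also defines an action of $\Jac(C)[2]$ on~$\sN$.

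The space $\sN(L)$ carries a universal module. Indeed, the moduli stack is a $\Gm$-gerbe over it. The line bundle with fiber $\Hom(L,\Nrd(P))$ has weight~$2$, and the determinant of cohomology has odd weight
\[
\chi(P)=2\deg L+4(1-g)-\deg D.
\]
So the gerbe is trivial. We denote a universal module on $\sN\times C$ by~$\cP$.

Finally, if $P_0$ is a module, then $\End_\cA(P_0)$ is a parabolic order with generic fiber~$A$. The functor $\Hom_\cA(P_0,-)$ identifies modules over the two orders, preserves stability, and divides norms by~$\Nrd(P_0)$.

\subsection{Norm divisors}

A divisor $\sum n_yy$ on $C_F$ is a \textsf{norm divisor} if each $n_y$ is the valuation at $y$ of the reduced norm of some element of~$A_F^\times$. Norm divisors form a group and are preserved by field extensions. This group contains all divisors with even coefficients and all points of~$D_F$. By Hensel's lemma it also contains every point $y\notin D_F$ at which the fiber of $\cA_F$ is a matrix algebra. Embedding modules in $A_F$, we see that the classes of norm divisors are exactly the norms of modules over~$F$.

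Let $\eta\in C(\kk(C))$ be the generic point. We will use the following condition, which depends only on~$A$:
\begin{equation}\label{eq:U}
\text{$\eta$ is linearly equivalent to a norm divisor on $C_{\kk(C)}$.}\tag{U}
\end{equation}

\begin{lemma}\label{lem:map-U}
If there is a $\Jac(C)[2]$-equivariant rational map $\Jac(C)\dashrightarrow\sN$ over~$\kk$, then~\eqref{eq:U} holds.
\end{lemma}

\begin{proof}
Put $F=\kk(C)$ and $L=\cO((\deg D)\eta-D)$. Twist the map by the $\Jac(C)[2]$-torsor of square roots of~$L$. Tensoring with these roots identifies the twisted source with $\Jac(C)_F$ and the twisted target with~$\sN(L)$. By the Nishimura lemma $\sN(L)$ has an $F$-point, so $L$ is the norm of a module. Since $D$ and $2\eta$ are norm divisors and $\deg D$ is odd, \eqref{eq:U} follows.
\end{proof}

\begin{lemma}\label{lem:vanishing}
Assume~\eqref{eq:U}. Let $\theta\in H^i(F(C),\ZZ/2)$ be unramified on~$C_F$ and killed by every extension of $F(C)$ that splits~$A$. Then $\theta=0$.
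\end{lemma}

\begin{proof}
Put $F'=F(C)$ and pull $\theta$ back to~$C_{F'}$. By the reciprocity law for residues~\cite[\S2]{Ro}, evaluation at closed points followed by corestriction defines a homomorphism
\[
\Pic(C_{F'})\longrightarrow H^i(F',\ZZ/2).
\]
It takes $\eta$ to~$\theta$. So it is enough to show that $\theta(y)=0$ whenever some $a\in A_{F'}$ has reduced norm of odd valuation at~$y$.

Let $K_y$ be the completion of $F'(C)$ at~$y$. The quadratic algebra $K_y[a]$ is either $K_y\times K_y$ or a ramified field extension. In both cases $A$ is split by a finite extension of $K_y$ with the same residue field. The inflation of $\theta(y)$ to this extension is therefore zero. Inflation is injective for complete discretely valued fields, hence $\theta(y)=0$.
\end{proof}

\section{A stable rationality construction}\label{sec:construction}

In this section we prove the conclusion of Theorem~\ref{thm:moduli} under the assumption~\eqref{eq:U}.

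\subsection{Sections with equal norms}

Let $M$ be a line bundle on~$C$. We say that $b'\in H^0(\cA\otimes M)$ is \textsf{good} if $\Nrd(b')\in H^0(M^2)$ has only simple zeros, none of them on~$D$. For a module $P$ over $F$ and an isomorphism $\nu\colon\Nrd(P)\to\cO$, consider the $F$-scheme $Q_M(P,\nu)$ of pairs
\[
(b,b')\in H^0(P\otimes M)\oplus H^0(\cA_F\otimes M),\qquad \nu(\Nrd b)=\Nrd b',\quad\text{$b'$ good}.
\]

\begin{lemma}\label{lem:sections}
Assume that $P$ has a rational section $b_0$ with $\nu(\Nrd b_0)=1$. If $\deg M\gg0$, then $Q_M(P,\nu)$ has a non-empty open subscheme that is an $F$-rational variety.
\end{lemma}

\begin{proof}
Equip $V=P\oplus\cA_F$ with the quadratic form $q(b,b')=\nu(\Nrd b)-\Nrd b'$ and its polar form $\langle-,-\rangle$. Let $\Lambda\subset V$ be the subbundle with generic fiber $\{(b_0a,a)\mid a\in A_F\}$, and put $W=V/\Lambda$. Then $\Lambda$ is isotropic of rank~$4$, so we have a map $W\to\Lambda^\vee$.

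The form $q$ is non-degenerate away from~$D$. Near a geometric point of $D$ with local parameter~$t$, each of its two summands is similar to $x_1x_2-tx_3x_4$. So $\det q$ vanishes there to order~$4$, and the determinant of $W\to\Lambda^\vee$ vanishes to order~$2$. Thus this map has rank~$4$ off~$D$ and rank at least~$2$ on~$D$.

Let $U\subset H^0(W\otimes M)$ be the open set of sections $w$ such that the induced map $\Lambda\to M$ is surjective and its kernel $\Lambda_w$ satisfies
\begin{equation}\label{eq:vanishing}
H^1(\Lambda_w\otimes M(-2y))=0\quad\text{for all geometric points $y$ of~$C_F$.}
\end{equation}
We claim that $U\neq\varnothing$. Fix a line bundle $M_1$ of degree greater than~$g$ such that $W\otimes M_1$ is globally generated. By the rank estimate, two general sections $w_1,w_2$ of $W\otimes M_1$ define a surjection $\Lambda\to M_1\oplus M_1$; let $\Lambda'$ be its kernel. Choose sections $s_1,s_2$ of $M\otimes M_1^{-1}$ without common zeros. Then $w=s_1w_1+s_2w_2$ defines a surjection $\Lambda\to M$, and there is an exact sequence
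\[
0\longrightarrow\Lambda'\otimes M\longrightarrow\Lambda_w\otimes M\longrightarrow M_1^{2}\longrightarrow0.
\]
Since $\Lambda'$ does not depend on~$M$, condition~\eqref{eq:vanishing} holds for $\deg M\gg0$. This proves the claim.

We may also assume that $H^1(\Lambda\otimes M)=0$ and $H^1(W\otimes M(-2y))=0$ for all~$y$. Choose a linear splitting $w\mapsto\tilde w$ of the surjection $H^0(V\otimes M)\to H^0(W\otimes M)$. For $l\in H^0(\Lambda\otimes M)$ we have
\[
q(\tilde w+l)=q(\tilde w)+\langle w,l\rangle .
\]
If $w\in U$, the linear map $l\mapsto\langle w,l\rangle$ is onto $H^0(M^2)$ by~\eqref{eq:vanishing}. Hence the isotropic sections of $V\otimes M$ lying over $U$ form an affine bundle $Q'\to U$. In particular, $Q'$ is rational.

It remains to check that $b'$ is good for general $v=(b,b')\in Q'$. Any $v\in Q'$ is a section of the smooth locus of the family of cones $\{q=0\}\subset V\otimes M$ over~$C_F$. Its normal bundle is $v^\perp\otimes M$, where $v^\perp$ is an extension of $W$ by~$\Lambda_w$. Thus $H^1(v^\perp\otimes M(-2y))=0$, so the map from $Q'$ to the space of $1$-jets at $y$ of sections of this family is smooth.

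If $y\notin D$, the function $\Nrd b'$ cuts out on the cone over $y$ the reduced divisor $\{\Nrd b=\Nrd b'=0\}$. So the jets on which it vanishes to order at least~$2$ have codimension at least~$2$. If $y\in D$, the cone is an irreducible quadric of rank~$4$ on which $\Nrd b'$ is not identically zero. Letting $y$ vary, we see that $b'$ is good on a dense open subset of~$Q'$.
\end{proof}

Now we let the module vary.

\begin{lemma}\label{lem:hecke}
If $\cA\otimes M$ has a good section, the quadruples $(P,\nu,b,b')$ with $(b,b')\in Q_M(P,\nu)$ have a fine moduli space~$\sH_M$, which is a $\kk$-rational variety.
\end{lemma}

\begin{proof}
Fix a good section~$b'$ and let $Z$ be the divisor of $\Nrd b'$. The section $b$ defines embeddings $\cA\subset P\otimes M\subset\cA(Z)$. The image of $P\otimes M$ in $\cA(Z)|_Z$ gives a right ideal of rank~$2$ in the Azumaya algebra~$\cA|_Z$. Conversely, such an ideal determines $P$ and~$b$ so that $\Nrd b$ has divisor~$Z$, and then the equation $\nu(\Nrd b)=\Nrd b'$ determines~$\nu$. These constructions work in families.

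Thus $\sH_M$ is fibered over the open set of good sections, and the fiber over $b'$ is the Weil restriction along $Z$ of the conic of such ideals. This conic has the $Z$-point $b'\cA|_Z$. Therefore the generic fiber is rational, and so is~$\sH_M$.
\end{proof}

We write $\sH_M^{\mathrm{s}}\subset\sH_M$ for the open subset where $P$ is stable.

\begin{corollary}\label{cor:stable}
The class of any norm divisor on $C_F$ is the norm of a stable module over~$F$. In particular, $\sN(\kk)\ne\varnothing$.
\end{corollary}

\begin{proof}
The class is the norm of a module~$P_0$. Replacing $\kk$ by $F$ and $\cA$ by $\End_\cA(P_0)$, we may assume that it is trivial. By Tsen's theorem, Lemma~\ref{lem:sections} applies to any stable module over $\bkk$ with trivial norm. So for $\deg M\gg0$ the set $\sH_M^{\mathrm{s}}$ is a non-empty open subset of a rational variety, and it has a $\kk$-point.
\end{proof}

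\subsection{Framings}

A \textsf{framing} of a module $P$ consists of an isomorphism $\nu\colon\Nrd(P)\to\cO$ and a generator $e$ of the $\cO_\tD$-module $P/P\mathfrak{r}$ such that $\nu(\Nrd e)=1$ on~$D$. Framings of the fibers of $\cP$ form a torsor $\sN^\fr\to\sN$ under the torus
\[
R=\{(c,z)\in\Gm\times\Res_{\tD/\kk}\Gm\mid \mathrm{N}_{\tD/D}(z)=c\}.
\]

\begin{proposition}\label{prop:framed}
If~\eqref{eq:U} holds, then $\sN^\fr$ is stably rational.
\end{proposition}

\begin{proof}
Let $(P,\nu,e)$ be the generic framed module, defined over $F=\kk(\sN^\fr)$. Choose a generator $b_0$ of its generic fiber, and put $f=\nu(\Nrd b_0)$ and
\[
\theta=(f)\cup\alpha\in H^3(F(C),\ZZ/2).
\]
Changing $b_0$ multiplies $f$ by a reduced norm, so it does not change~$\theta$. At a point $y\notin D_F$ we can take for $b_0$ a local generator; then $(f)$ and $\alpha$ are both unramified at~$y$. At a point $y\in D_F$ we can take a lift of~$e$; then $f(y)=1$, so $f$ is a square in the completion. Thus $\theta$ is unramified, and $\theta=0$ by Lemma~\ref{lem:vanishing}. The vanishing of $(f)\cup\alpha$ implies that $f$ is a reduced norm~\cite[Theorem~12.2]{MS}. So we may assume $f=1$ and choose $M$ as in Lemma~\ref{lem:sections}.

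Let $T\to\sN^\fr$ be the family of the schemes~$Q_M$. It maps to~$\sH_M^{\mathrm{s}}$. A point over $(P,\nu,b,b')$ consists of an isomorphism of $P$ with the corresponding fiber of~$\cP$ and an element $e$ such that $(\nu,e)$ is a framing. The isomorphisms form a $\Gm$-torsor. The elements $e$ form a torsor under the Weil restriction to $\kk$ of the norm one torus of~$\tD/D$. This torus is rational, and the torsor has the section $e=b\,b'^{-1}$. By Lemma~\ref{lem:hecke}, $T$ is an integral $\kk$-rational variety.

In particular, the generic fiber of $T\to\sN^\fr$ is integral. It is $F$-rational by Lemma~\ref{lem:sections}, and the proposition follows.
\end{proof}

To remove the framing we argue as in~\cite[Proposition~3]{BCSS}.

\begin{theorem}\label{thm:U}
If~\eqref{eq:U} holds, then $\sN$ is stably rational if and only if $\Pic(\sN_\bkk)$ is stably permutation.
\end{theorem}

\begin{proof}
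The geometric Picard group of a smooth projective stably rational variety is stably permutation~\cite[\S2.A]{CTS}. Conversely, assume that $\Pic(\sN_\bkk)$ is stably permutation. By Corollary~\ref{cor:stable} there is a stable module $P_0$ over $\kk$ with trivial norm. Replacing $\cA$ by $\End_\cA(P_0)$, we may assume that $\cA$ itself is stable. Then the torsor $\sN^\fr$ is trivial over the point $[\cA]$, so it is induced from a universal torsor~\cite[\S2]{CTS}. The structure group of the latter has stably permutation character lattice, so its torsors over fields are trivial. Hence $\sN^\fr$ is birational to $\sN\times R$.

By Proposition~\ref{prop:framed} this product is stably rational. It follows that $\Pic(\bar R_\bkk)$ is stably permutation for a smooth compactification $\bar R$ of~$R$. For a torus this property implies stable rationality~\cite[\S4.7]{Vos}. Thus $R$ is stably rational, and so is~$\sN$.
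\end{proof}

Together with Lemma~\ref{lem:map-U} this proves the first case of Theorem~\ref{thm:moduli}. The second case follows from Proposition~\ref{prop:pac} below.

\section{Threefolds of type \type{1,1,1,1} as moduli spaces}\label{sec:threefolds}

In this section and the next, $g=1$ and $\deg D=3$.

\subsection{Contractions over~$\bkk$}

Over $\bkk$ the order $\cA$ lies in eight maximal orders $\End(E_0)$, indexed by the sections of $\tD\to D$. Changing a section at one point replaces $E_0$ by an elementary transformation and changes the parity of its degree. We call the four orders with $\deg E_0$ odd the \textsf{odd orders}.

\begin{lemma}\label{lem:geometry}
Assume that $\kk=\bkk$.
\begin{enumerate}
\item The variety $\sN_\cA$ is a Fano threefold of type~\type{1,1,1,1}, and its extremal contractions are in natural bijection with the odd orders.
\item Let $X$ be a threefold of this type and let $x\in X$ lie outside the four exceptional divisors. Then $(X,x)\cong(\sN_\cA,[\cA])$ for a pair $(C,\cA)$ that is unique up to isomorphism, and the homomorphism $\Aut(C,\cA)\to\Aut(X,x)$ is injective.
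\end{enumerate}
\end{lemma}

\begin{proof}
(i) Write $D=p_1+p_2+p_3$ and fix an odd order, with $\deg E_0=1$. Let $E_1$ be the unique stable bundle of rank~$2$ with determinant $\det E_0$. Its line subbundles of degree~$0$ are parameterized by $\Gamma=\Pic^0(C)$. By~\cite{At} the ruled surface $\PP(E_1)\to C$ is isomorphic to $\Sym^2\Gamma\to\Pic^2(\Gamma)$, and these subbundles correspond to the curves $\gamma+\Gamma$. So the natural map
\[
\Gamma\longrightarrow\textstyle\prod_i\PP(E_1|_{p_i})=(\PP^1)^3
\]
is given by the three distinct pencils $p_i\in\Pic^2(\Gamma)$. It is an embedding whose image lies on no divisor of multidegree $(1,1,0)$, $(1,0,1)$ or $(0,1,1)$. The image lies on a pencil of divisors of multidegree $(1,1,1)$. These are therefore irreducible, and comparing degrees shows that $\Gamma$ is their base scheme. Hence the blowup of $\Gamma$ has type~\type{1,1,1,1}.

Consider parabolic bundles with determinant $\det E_0$ and weights $(0,w)$, where $0<w\le\frac12$. A subbundle of degree $d$ containing $m$ of the lines violates stability if and only if $(2d-1)+(2m-3)w\ge0$. The only wall is $w=\frac13$, with $(d,m)=(0,3)$ or $(1,0)$. Below the wall the underlying bundle is~$E_1$ and the moduli space is~$(\PP^1)^3$. Crossing the wall replaces $\gamma\in\Gamma$ by the projective line $\ell_\gamma$ of non-split parabolic extensions
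\begin{equation}\label{eq:extension}
0\longrightarrow\det E_0\otimes\gamma^{-1}\longrightarrow E\longrightarrow\gamma\longrightarrow0
\end{equation}
in which the subbundle contains none of the lines. By~\cite[\S3]{BH} or~\cite[\S7]{Th} this transformation is the blowup of~$\Gamma$; compare~\cite{Bo}. Its exceptional divisor is the locus where $E$ is unstable.

Any other odd order differs from the chosen one at two points, say $p_1$ and~$p_2$. Take $E=E_1$ with the lines at $p_1,p_2$ contained in a subbundle of degree~$0$ and the third line general. This parabolic bundle is stable, and its elementary transformation at $p_1,p_2$ has degree $-1$ and contains a line bundle of degree~$0$. So it lies on the exceptional divisor for the second order but not for the first. Thus the odd orders give four distinct contractions, and these are all the extremal contractions.

(ii) Fix a contraction $\pi\colon X\to(\PP^1)^3$ with center~$\Gamma$. The three pencils $p_i$ on $\Gamma$ are distinct. Otherwise some fiber of a projection $(\PP^1)^3\to(\PP^1)^2$ would be bisecant to~$\Gamma$, and its strict transform would have anticanonical degree~$0$. Put $C=\Pic^2(\Gamma)$, $D=p_1+p_2+p_3$ and $\PP(E_0)=\Sym^2\Gamma$. The coordinates of $\pi(x)$ give lines in the fibers of $E_0$ over~$D$, hence an order~$\cA$. By the proof of~(i) we have $(X,x)\cong(\sN_\cA,[\cA])$.

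Conversely, for any such pair $\pi$ corresponds to an odd order $\End(E_0)$. Since $x$ is not on the exceptional divisor, $E_0=E_1$, so the pair is the one just constructed. Finally, an automorphism of $(C,\cA)$ that acts trivially on $X$ preserves this odd order and acts trivially on~$\Gamma$. Hence it acts trivially on $\PP(E_0)=\Sym^2\Gamma$ and is the identity.
\end{proof}

\subsection{Descent}

\begin{proposition}\label{prop:descent}
Let $X$ be a threefold of type~\type{1,1,1,1} with $X(\kk)\ne\varnothing$. Then $X\cong\sN_\cA$ for a pair $(C,\cA)$ defined over~$\kk$, with $\cA$ stable and $[\cA]$ outside the exceptional divisors.
\end{proposition}

\begin{proof}
The group $\Aut(X_\bkk)$ is finite, because a subgroup of finite index acts faithfully on $\Gamma$ and preserves a class of degree~$2$. The threefold $X$ is unirational~\cite[\S4.3]{KP}. So there is a point $x\in X(\kk)$ outside the exceptional divisors with trivial stabilizer.

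Let $(C,\cA)$ be the pair over $\bkk$ attached to $(X_\bkk,x)$. By Lemma~\ref{lem:geometry}(ii) it is isomorphic to each of its Galois conjugates by a unique isomorphism. By uniqueness these isomorphisms form a descent datum, so $(C,\cA)$ is defined over~$\kk$. The isomorphism $(X,x)\cong(\sN_\cA,[\cA])$ over $\bkk$ is also unique, hence it is defined over~$\kk$.
\end{proof}

\begin{lemma}\label{lem:four}
Let $X=\sN_\cA$ and assume that $\rho(X)=1$. If $W$ is an integral $\kk$-variety and $A$ splits over $\kk(W)(C)$, then the number of geometric components of $W$ is divisible by~$4$.
\end{lemma}

\begin{proof}
The residue of $\alpha$ vanishes over $\kk(W)$, so $\tD\to D$ has a section over this field. Either this section or the complementary one gives an odd order. Hence the Galois group of the algebraic closure of $\kk$ in $\kk(W)$ fixes one of the four contractions. Since $\rG_X$ is transitive, the degree of this field over $\kk$ is divisible by~$4$.
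\end{proof}

\subsection{The intermediate Jacobian}\label{ss:jacobian}

Let $X=\sN_\cA$. Fix an odd order over~$\bkk$, and let $\cE$ be the corresponding rank~$2$ bundle on $(X\times C)_\bkk$. Thus $\cP=E_0^\vee\otimes\cE$ over $C\setminus D$. The correspondence $\rc_2(\cE)$ induces homomorphisms
\[
u\colon\Jac(C)_\bkk\longrightarrow J_\bkk,\qquad v\colon J_\bkk\longrightarrow\Jac(C)_\bkk .
\]

\begin{lemma}\label{lem:jacobian}
The maps $u$ and $v$ are isomorphisms defined over~$\kk$, and $vu=\pm1$. They identify the action of $\Jac(C)[2]$ on $X$ with the action of $J[2]$ described in~\S\ref{ss:results}.
\end{lemma}

\begin{proof}
Every divisor class on $(X\times C)_\bkk$ is a sum of pullbacks from the factors, so products of divisors induce zero homomorphisms. The same holds for cycles supported over points of~$C$. Therefore $\rc_2(\cP)$ induces $2u$ and~$2v$, and $u$, $v$ are defined over~$\kk$.

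On $\ell_\gamma\times C$ the bundle $\cE$ is the universal extension~\eqref{eq:extension}, with the subbundle twisted by $\cO(j+1)$ and the quotient by $\cO(j)$ for some fixed~$j$. So $\rc_2(\cE)$ takes $\ell_\gamma$ to the class $\gamma+j\,\rc_1(E_0)$. The family of lines $\ell_\gamma$ identifies the Jacobian of $\Gamma$ with~$J_\bkk$, hence $v$ is an isomorphism. Up to sign, $u$ is dual to $v$ for the principal polarizations. Thus $vu$ is a self-dual automorphism of an elliptic curve, that is,~$\pm1$.

Finally, tensoring by $a\in\Jac(C)[2]$ acts on each factor of $(\PP^1)^3$ and translates $\Gamma=\Pic^0(C)$ by~$a$.
\end{proof}

In particular, the action of $J[2]$ is independent of the contraction, and it is defined over $\kk$ if $X(\kk)\neq\varnothing$. Passing to the regular extension $\kk(X)$ shows that this holds for every~$X$.

\section{From the diagonal to an equivariant morphism}\label{sec:converse}

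In this section we finish the proof of Theorem~\ref{thm:main}. Let $X=\sN_\cA$ be as in Proposition~\ref{prop:descent}. In Lemmas~\ref{lem:generator} and~\ref{lem:cycle} and Proposition~\ref{prop:map} we assume that $\rho(X)=1$ and that $X$ is universally $\CH_0$-trivial.

\subsection{A cycle of codimension~$2$}

\begin{lemma}\label{lem:generator}
The generic fiber of $\cP$ has a generator $b$ such that the divisor of $\Nrd b$ on $X\times C$ is pulled back from~$X$.
\end{lemma}

\begin{proof}
Put $F=\kk(X)$ and let $P$ be the generic module. The points $[P]$ and $[\cA]$ are rationally equivalent on~$X_F$, so their structure sheaves have the same class in $K_0(X_F)$. The integral transform with kernel $\cP$ then gives $[P]=[\cA_F]$ in the Grothendieck group $G_0(\cA_F)$ of coherent $\cA_F$-modules. Consider the localization sequence
\[
K_1(A_F)\longrightarrow G_0(\text{torsion $\cA_F$-modules})\longrightarrow G_0(\cA_F).
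\]
A generator $b$ of the generic fiber of $P$ defines a class in the middle group, its virtual cokernel, which maps to $[P]-[\cA_F]=0$. Since $A_F^\times\to K_1(A_F)$ is onto, we can make this class zero by multiplying $b$ by an element of~$A_F^\times$. The length of the virtual cokernel at a point of $C_F$ is twice the order of $\Nrd b$ there. So $\Nrd b$ now has no zeros or poles on~$C_F$.
\end{proof}

A class $\zeta\in\CH^2(X_{\bkk(C)})$ extends to $(C\times X)_\bkk$. It therefore induces a homomorphism $[\zeta]\in\Hom(\Jac(C)_\bkk,J_\bkk)$, which does not depend on the extension.

\begin{lemma}\label{lem:cycle}
There is a codimension~$2$ cycle $z$ on $X_{\kk(C)}$ such that $[z]\equiv u$ modulo $2\Hom(\Jac(C)_\bkk,J_\bkk)$.
\end{lemma}

\begin{proof}
Put $X'=X_{\kk(C)}$ and take $b$ from Lemma~\ref{lem:generator}. Choose a divisor $B$ on $X'$ so that $b$ is a regular section of $\cP(B)$ that does not vanish on any divisor. Let $\sum m_iT_i$ be the divisor of the reduced norm of this section. It differs from the original divisor of $\Nrd b$ by~$2B$. So if $m_i$ is odd, $T_i$ is the base change of a prime divisor $W_i\subset X$.

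Let $S$ be the conic over $\kk(C)$ of $2$-dimensional right ideals $I\subset A$. Let $Z\subset X'\times S$ be the subscheme defined by $bI=0$. Over $\bkk(C)$ we have $S=\PP^1$, the section $b$ is a map $\cO^{\oplus2}\to\cE(B)$, and $Z$ is the zero locus of the corresponding section of $\cE(B)\boxtimes\cO(1)$. At the generic point of a geometric component of~$T_i$, this map is equivalent to $\mathrm{diag}(1,t^{m_i})$, where $t$ is a uniformizer. It follows that $Z$ has codimension~$2$ and its cycle is
\[
z\times S+\textstyle\sum m_i\tilde T_i .
\]
Here $z$ is a cycle on $X'$ supported on the locus $\{b=0\}$, and $\tilde T_i\to T_i$ is birational. Now intersect with $X'\times\{s\}$ for a point $s\in S(\bkk(C))$. Since $[\rc_2(\cE(B))]=u$, we obtain
\[
u=[z]+\textstyle\sum m_i[\tilde T_i|_s].
\]

It remains to show that $[\tilde T_i|_s]$ is divisible by $2$ when $m_i$ is odd. In this case $\tilde T_i$ gives a point of $S$ over $\kk(W_i)(C)$. By Lemma~\ref{lem:four} the number of components $\tilde T_{ij}$ of $\tilde T_i$ over $\bkk(C)$ is divisible by~$4$. The homomorphisms $[\tilde T_{ij}|_s]$ do not depend on~$s$, so the Galois group permutes them transitively. But it acts on $\Hom(\Jac(C)_\bkk,J_\bkk)\cong\End(J_\bkk)$ through a group of order at most~$2$. Hence each homomorphism occurs in $\sum_j[\tilde T_{ij}|_s]$ an even number of times.
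\end{proof}

\subsection{The criterion}

From now on we identify $J$ with $\Jac(C)$ by means of~$v$.

\begin{proposition}\label{prop:map}
There is a $J[2]$-equivariant morphism $J\to X$ over~$\kk$.
\end{proposition}

\begin{proof}
Extend $z$ to $C\times X$ and push it forward along the map $C\to J$, $y\mapsto3y-D$. We get a cycle $\zeta$ on $J\times X$, defined over~$\kk$, that induces~$3[z]$. Let $\cO_\zeta$ be the corresponding linear combination of structure sheaves. Writing $p\colon J\times X\times C\to J\times C$ for the projection, consider the classes
\[
\cG=\mathbf{R}p_*(\cO_\zeta\otimes\cP),\qquad \cG_0=\mathbf{R}p_*(\cO_\zeta\otimes\cE).
\]
The first is a class of coherent $\cA$-modules defined over~$\kk$. Geometrically it equals $E_0^\vee\otimes\cG_0$ over $C\setminus D$.

The line bundle $\det\cG_0$ induces an endomorphism $\varphi$ of~$J_\bkk$. The only odd cohomology of $X_\bkk$ is~$H^3$. So in the Grothendieck--Riemann--Roch formula only the term $\zeta\cdot\mathrm{ch}_2(\cE)$ contributes to~$\varphi$. Lemmas~\ref{lem:jacobian} and~\ref{lem:cycle} now give
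\begin{equation}\label{eq:phi}
\varphi=-3\,v\circ[z]\equiv1\pmod 2 .
\end{equation}

Put $F=\kk(J)$ and let $\xi\in J(F)$ be the generic point. By Lemma~\ref{lem:four}, $A_F$ is a division algebra. So the restriction of $\cG$ to $(C\setminus D)_F$ is a linear combination of $[\cA_F]$ and the classes of simple torsion modules. Under the Morita equivalence over~$\bar F$, the simple module at $y$ becomes a sheaf with divisor $y$ if the fiber of $\cA_F$ at $y$ is split, and with divisor $2y$ otherwise. In both cases this is a norm divisor. Taking determinants, we find a norm divisor on $C_F$ whose geometric class is $\varphi(\xi)+c$ with $c\in\Pic(C_\bkk)$.

Pulling back along multiplication by $2$ on~$J$ gives a norm divisor of class $2\varphi(\xi)+c$. The difference of the two is a norm divisor of class~$\varphi(\xi)$. By Corollary~\ref{cor:stable} there is a stable module $P(\xi)$ over $F$ with this norm. The module
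\[
P(2\xi)\otimes\varphi(\xi)^{-1}
\]
is stable and has trivial norm. It defines a rational map, hence a morphism, $J\to X$. By~\eqref{eq:phi}, replacing $\xi$ by $\xi+a$ with $a\in J[2]$ tensors this module by~$a$. So the morphism is equivariant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The implications (i)$\Rightarrow$(ii)$\Rightarrow$(iii) hold for any smooth projective variety, see~\cite[\S1]{CTP}. Propositions~\ref{prop:descent} and~\ref{prop:map} give (iii)$\Rightarrow$(iv).

Assume~(iv). The image of the origin is a $\kk$-point, so $X\cong\sN_\cA$ by Proposition~\ref{prop:descent}. Lemmas~\ref{lem:jacobian} and~\ref{lem:map-U} show that~\eqref{eq:U} holds. Since $\Pic(X_\bkk)$ is a permutation module, $X$ is stably rational by Theorem~\ref{thm:U}.
\end{proof}

\section{Examples}\label{sec:examples}

In this section we prove Theorem~\ref{thm:examples}.

\subsection{Pseudo-algebraically closed fields}

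A field is pseudo-algebraically closed if every geometrically integral variety over it has a point. Finite extensions inherit this property, and every field has a regular extension with this property~\cite[Chapters~11 and~13]{FJ}. Over such a field, Severi--Brauer varieties and torsors under abelian varieties are trivial. Hence every smooth projective curve has trivial Brauer group.

\begin{proposition}\label{prop:pac}
If $\kk$ is pseudo-algebraically closed, then~\eqref{eq:U} holds for any parabolic order on a curve $C$ of any genus.
\end{proposition}

\begin{proof}
Choose a line bundle $M_1$ on $C$ of large odd degree. For each closed point $p\in D$ we choose a non-zero section $s_p$ of $M_1(p)$ on~$C_{\kk(p)}$, where $p$ is viewed as a $\kk(p)$-point. If $\tD$ is non-split over~$p$, with residue field~$\kk'$, we require the divisor of $s_p$ to be reduced and to be the norm of an effective divisor on~$C_{\kk'}$. This is possible: the effective divisors whose norm lies in $|M_1(p)|$ form a Severi--Brauer scheme over a torsor under an abelian variety, and the general one has reduced norm. The residue field of each zero of $s_p$ then contains~$\kk'$.

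Let $\Delta\subset C\times C$ be the diagonal. For $\deg M_2\gg0$ the sections $s_p$ extend from $C\times D$ to a section of $\cO(\Delta)\otimes(M_1\boxtimes M_2^2)$. Let $Z$ be its divisor. Pull $\alpha$ back by the second projection to the normalization of a component of~$Z$. By the choice of the $s_p$ this class has no residues, so it is zero. Therefore the generic fiber of $Z$ over the first factor is a norm divisor. Its class is $\eta+2\,\rc_1(M_2)$, and~\eqref{eq:U} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:examples}(i)]
The first statement follows from Propositions~\ref{prop:descent} and~\ref{prop:pac} and Theorem~\ref{thm:U}. For the second, apply the first to a regular pseudo-algebraically closed extension of~$\kk$. A birational map over this extension is defined over a finitely generated subextension.
\end{proof}

\subsection{An example over~$\QQ$}

As in~\cite{BCSS}, we use a quaternion algebra that is split by the square root of the discriminant of a cubic.

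\begin{proof}[Proof of Theorem~\ref{thm:examples}(ii)]
Consider the triple covering
\[
s=\lambda(x)=(x^3+6x+1)/x^2
\]
of the $s$-line. The discriminant of $x^3-sx^2+6x+1$ is
\[
d(s)=4s^3+36s^2-108s-891,\qquad\text{and}\qquad d(-5)=49 .
\]
The covering is simply branched over $\infty$ and over the roots of~$d$, which are the images of the roots of $x^3-6x-2$. The latter polynomial is irreducible with discriminant~$756$. So a root $\vartheta$ of $d$ generates a cubic field $L$ whose Galois closure has group~$\fS_3$.

The quaternion algebra $(d(s),-5-s)$ over $\QQ(s)$ has trivial residues at $-5$ and~$\infty$. Its residue at $\vartheta$ is $\delta=-5-\vartheta$. This element has norm~$49/4$. It is not a square in~$L$, because $d$ has a positive real root.

Next we construct a second triple covering. Let $r\in L$ be a non-zero element of trace~$0$, with minimal polynomial $x^3-ax-2b$. The function $\lambda'=(x^3+ax+b)/x^2$ is simply branched over $\infty$ and over the three conjugates of $\vartheta'=2r-b/r^2$. The affine equivalence class of this triple is not constant in~$r$: when the conjugates of $r$ specialize to $(1,1,-2)$, the triple specializes to $(3,3,-15/4)$. So for general $r$ the element $\mu\in\mathrm{PGL}_2(\QQ)$ with $\mu(\vartheta')=\vartheta$ does not fix~$\infty$. Then $\psi=\mu\circ\lambda'$ is simply branched over the roots of $d$ and over one more point, different from~$\infty$.

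Let $C$ be the smooth projective model of the curve $\lambda(x)=\psi(t)$. It is geometrically connected, because the two triple coverings are not geometrically isomorphic. The map $t\colon C\to\PP^1$ has degree~$3$ and six simple branch points: the three poles of~$\psi$, and the three points over the roots of $d$ at which $\psi$ is unramified. Hence $C$ has genus~$1$.

The fiber of $s\colon C\to\PP^1$ over each root of $d$ has ramification type $(2,2,2,2,1)$. So the algebra $A=(d(s),-5-s)$ over $\QQ(C)$ is ramified at exactly one closed point $D\cong\operatorname{Spec}L$, and $\tD=\operatorname{Spec}L(\sqrt\delta)$. Let $\cA\subset A$ be a maximal order and put $X=\sN_\cA$. By Lemma~\ref{lem:geometry} this is a threefold of type~\type{1,1,1,1}.

The group $\rG_X\subset\fS_4=(\ZZ/2)^2\rtimes\fS_3$ is the Galois group of the normal closure of~$L(\sqrt\delta)$. It maps onto~$\fS_3$, so it is $\fS_3$ or~$\fS_4$. In the first case $\delta$ or $756\,\delta$ would be a square in~$L$. But $\delta$ is not a square, and the norm of $756\,\delta$ is not a square either. Thus $\rG_X=\fS_4$.

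It remains to check~\eqref{eq:U}. Let $h$ be the class of a fiber of~$t$. The sum of the three fibers that meet $D$ has the form $D+2D'$, so $3h$, and hence~$h$, is the class of a norm divisor. The fiber through $\eta$ is $\eta+y$, where $y$ consists of the other two roots of the cubic $x^3-sx^2+6x+1$. Since $d(s)$ is a square on~$y$, the algebra $\cA$ splits there, and $y$ is a norm divisor. Thus $\eta\sim h-y$ is equivalent to a norm divisor, and $X$ is stably rational by Theorem~\ref{thm:U}.
\end{proof}

\subsection{Generic divisors}

\begin{proof}[Proof of Theorem~\ref{thm:examples}(iii)]
Let $y$ be the fixed point, let $\mathfrak{P}\cong\PP^{14}$ be the linear system of divisors through~$y$, and let $X$ be its generic member. It is smooth, with $\rho(X)=1$, see~\cite[\S7]{KP}. Write $X=\sN_\cA$ as in Proposition~\ref{prop:descent}. Over $F=K(\mathfrak{P})$ one contraction $\pi$ is defined, together with its center~$\Gamma$ and the corresponding odd order. This order is an Azumaya algebra, so $\alpha$ is unramified on~$C_F$.

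Assume that $X$ is stably rational. Then~\eqref{eq:U} holds by Theorem~\ref{thm:main} and Lemma~\ref{lem:map-U}, so $\alpha_F=0$ by Lemma~\ref{lem:vanishing}. Thus the odd order is $\End(E_0)$ for a stable bundle $E_0$ on $C_F$ of some degree $2m+1$. The curve $\Gamma$ of its maximal subbundles is $\Pic^m(C_F)$. It receives a morphism from~$C_F$, so it has a zero-cycle of degree~$3$.

On the other hand, consider over $\bkk$ the variety of pairs consisting of a member of $\mathfrak{P}$ and a point of $(\PP^1)^3\setminus\{\pi(y)\}$ whose preimage in $(\PP^1)^4$ lies on that member. This variety is a $\PP^{12}$-bundle over $(\PP^1)^3\setminus\{\pi(y)\}$, and its generic fiber over $\mathfrak{P}$ is~$\Gamma$. Therefore the Picard group of $\Gamma$ over $\bkk(\mathfrak{P})$ is generated by the three pencils of degree~$2$. This contradicts the existence of a zero-cycle of odd degree.
\end{proof}

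\end{document}
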